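\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\cD{{\mathcal D}}
\def\cL{{\mathcal L}}
\def\Ric{{\rm Ric}}
\def\reg{{\rm reg}}
\def\db{\bar\partial}
\def\ii{\sqrt{-1}}

\begin{document}
\title{On conic K\"ahler-Einstein metrics and the heat kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

By the work of Chen-Donaldson-Sun \cite{CDS} and Tian \cite{Ti15}, {\it every K-polystable Fano manifold carries a K\"ahler-Einstein metric}. Tian and Wang \cite{TW} extended this to pairs with normal crossing boundary. We give a short proof of their theorem which uses neither Gromov-Hausdorff limits nor the minimal model program.

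We first fix the terminology. A log Fano manifold $(M,D)$ consists of a compact connected K\"ahler manifold $M$ of dimension $n$ and a divisor $D=\sum_i(1-\beta_i)D_i$ with simple normal crossing support and $\beta_i\in(0,1)\cap\QQ$, such that $L=-(K_M+D)$ is ample. We allow $D=0$.

\begin{defi}
A conic K\"ahler metric on $(M,D)$ is a K\"ahler metric $\omega$ outside the support of $D$ which, in local coordinates where this support is $\{z_1\cdots z_d=0\}$ and $D_i=\{z_i=0\}$, is uniformly equivalent to
$$\sum_{i\le d}\frac{\ii\,dz_i\wedge d\bar z_i}{|z_i|^{2-2\beta_i}}+\sum_{i>d}\ii\,dz_i\wedge d\bar z_i .$$
It is K\"ahler-Einstein if $\Ric(\omega)=\omega+2\pi[D]$ as currents.
\end{defi}

Berman \cite{Ber} showed that such a metric can exist only if $(M,D)$ is log K-polystable (see Definition \ref{stable}). Two routes to the converse are known. The first, taken in \cite{TW}, derives a partial $C^0$-estimate from the Cheeger-Colding theory and an analysis of the singular sets of tangent cones, following \cite{DS,CDS,Ti15}. Liu and Sz\'ekelyhidi \cite{LS} proved this estimate for non-collapsed metrics with only a lower Ricci bound, using in addition Perelman's pseudolocality. The second route obtains the metric from a uniform version of stability \cite{BBJ,Li22,Zh}. To reach polystability it needs the finite generation theorem of Liu-Xu-Zhuang \cite{LXZ}, which rests on the minimal model program and the boundedness of complements.

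The result to be proved is the main theorem of \cite{TW}. No assumption is made on the automorphism group or on the positivity of the $D_i$.

\begin{theo}\label{main}
A log K-polystable log Fano manifold $(M,D)$ admits a conic K\"ahler-Einstein metric with angle $2\pi\beta_i$ along $D_i$.
\end{theo}

We keep the outer scheme of \cite{CDS,Ti15,TW}: vary the angle along an auxiliary divisor, take a projective limit, and turn the limit into a test configuration. The main new point is a direct proof of the partial $C^0$-estimate of \cite{LS}. We write down an almost holomorphic section on the manifold itself. Its length is the square root of the heat kernel, at a time when the entropy is almost stationary. Its phase comes from volume comparison on the unit circle bundle and one linear elliptic equation. No limit space appears in this argument, so there is no singular set to cut off.

The other steps are shortened too. In Section 2 we smooth the conic metrics with the Aubin-Yau theorem. Sections 3 and 4 contain the partial $C^0$-estimate and the construction of the projective limit. In Section 5, the Leray-Schauder theorem replaces openness in the continuity method, and reductivity is proved directly, without the uniqueness theorems of \cite{Bo,BBEGZ}. Apart from textbook material, we quote the results of Ko\l odziej, Guenancia-P\u aun and Aubry stated in Section 2, and the heat kernel bounds stated in Section 3. Borrowed ideas are credited where they are used.

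\section{Smoothing the conic metrics}

We put $d^c=\frac{\ii}{2}(\db-\partial)$, so that $dd^c=\ii\,\partial\db$. The Bedford-Taylor calculus of bounded plurisubharmonic (psh) functions is used freely; see \cite{GZ}.

Fix a K\"ahler form $\omega_0\in2\pi c_1(L)$ and an integer $\lambda\ge2$ such that $\lambda D$ is integral and $\lambda L$ is very ample. Choose a smooth $E\in|\lambda L|$ such that $E+\sum D_i$ is a simple normal crossing divisor, and set
$$\Gamma_t=D+\tfrac{1-t}{\lambda}E,\qquad 0\le t\le1 .$$
Let $S_i,S_E$ be defining sections of $D_i,E$. Choose Hermitian metrics $h_i,h_E$ and a smooth volume form $\Omega$ whose curvatures satisfy $R(h_E)=\lambda\omega_0$ and $\Ric(\Omega)=\omega_0+\sum(1-\beta_i)R(h_i)$. The measures
$$\mu_t=|S_E|^{-2(1-t)/\lambda}\prod_i|S_i|^{-2(1-\beta_i)}\,\Omega$$
have densities bounded below by a positive constant and above by a fixed $L^p$ function, for some $p>1$. A {\it solution at time $t$} is a bounded $\omega_0$-psh function $\varphi$ such that, for some constant $c>0$,
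\begin{equation}\label{path}
(\omega_0+dd^c\varphi)^n=c\,e^{-t\varphi}\mu_t,\qquad\sup\varphi=0 .
\end{equation}
Then $\omega=\omega_0+dd^c\varphi$ satisfies $\Ric(\omega)=t\omega+2\pi[\Gamma_t]$. We quote three results.

\vskip 0.1in\noindent
(a) (\cite{Ko}) Let $p>1$, $0\le F\in L^p$ and $\int F\omega_0^n=\int\omega_0^n$. There is a unique bounded $\omega_0$-psh function $w$ with $(\omega_0+dd^cw)^n=F\omega_0^n$ and $\sup w=0$, and a H\"older norm of $w$ is bounded in terms of $\|F\|_{L^p}$. Consequently $F\mapsto w$ is a continuous compact map from $L^p$ to $C^0$.

\vskip 0.1in\noindent
(b) (\cite[Theorem A]{GP}) Every solution of \eqref{path} defines a conic K\"ahler metric on $(M,\Gamma_t)$. Real coefficients are allowed here.

\vskip 0.1in\noindent
(c) (\cite{Au}) For $m\ge2$ there is $\epsilon(m)>0$ with the following property. Let $\underline{\Ric}$ be the least Ricci eigenvalue of a closed Riemannian $m$-manifold. If the average of $(m-1-\underline{\Ric})_+^m$ is less than $\epsilon(m)$, then the diameter is at most $2\pi$.
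\vskip 0.1in

By (b), our task is to find a solution at time $1$. The next statement is a variant of \cite[Theorem 2.1]{TW}.

\begin{theo}\label{smooth}
For each $t_0>0$ there is a constant $A$ such that every solution $\varphi$ at a time $t\in[t_0,1)$ is the uniform limit of smooth functions $\varphi_\nu$ for which $\omega_\nu=\omega_0+dd^c\varphi_\nu$ is K\"ahler and
$$\Ric(\omega_\nu)\ge-A\omega_\nu,\qquad{\rm diam}(M,\omega_\nu)\le A .$$
\end{theo}

\begin{proof}
Take $A>0$ with $\vartheta=\Ric(\omega_0)+A\omega_0>0$, and define $\psi$ by $\omega^n=e^{A\varphi-\psi}\omega_0^n$. The function $\psi$ has logarithmic poles along $\Gamma_t$. Elsewhere it is smooth and $\vartheta+dd^c\psi=(t+A)\omega$. Let $\kappa$ be smooth and convex, with $\kappa(x)=0$ for $x\le-1$ and $\kappa(x)=x$ for $x\ge1$. Then $\psi_\nu=\kappa(\psi+\nu)-\nu$ is smooth, decreases to $\psi$, and satisfies $\vartheta+dd^c\psi_\nu\ge0$. By the Aubin-Yau theorem we can solve
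$$\omega_\nu^n=e^{A\varphi_\nu-\psi_\nu}\omega_0^n ,$$
and then $\Ric(\omega_\nu)=-A\omega_\nu+\vartheta+dd^c\psi_\nu\ge-A\omega_\nu$.

Let $w_\nu$ be given by (a) for the normalized density $c_\nu e^{A\varphi-\psi_\nu}$. Then $c_\nu\to1$ and $w_\nu\to\varphi$ uniformly. So this density is $e^{Aw_\nu-\psi_\nu+o(1)}$ with a uniform error, and the comparison principle gives $\|\varphi_\nu-w_\nu\|_{C^0}\to0$. Hence $\varphi_\nu\to\varphi$ uniformly, and $\omega_\nu^n\le2\omega^n$ for large $\nu$.

Let $x_1,\dots,x_n$ be the eigenvalues of $\omega_\nu$ with respect to $\omega$ outside $\Gamma_t$. We have $\int\sum(x_i-1)\,\omega^n=0$ because the two forms are cohomologous. Also $\sum\log x_i=A(\varphi_\nu-\varphi)-(\psi_\nu-\psi)\to0$ in $L^1(\omega^n)$. Therefore
$$\int_M\sum_i(x_i-1-\log x_i)\,\omega^n\to0,$$
and $x_i\to1$ in measure. On $\{\psi>1-\nu\}$ we have $\Ric(\omega_\nu)=(t+A)\omega-A\omega_\nu$. Thus $\Ric(\omega_\nu)\ge\frac{t_0}{2}\omega_\nu$ outside a set whose $\omega_\nu$-volume tends to $0$, and on that set $\Ric(\omega_\nu)\ge-A\omega_\nu$. After rescaling, (c) bounds the diameter in terms of $n$ and $t_0$ for large $\nu$. It remains to enlarge $A$.
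\end{proof}

\section{Basic estimates under a lower Ricci bound}

In this section and in Theorem \ref{partial}, $(M,\omega)$ is any smooth compact K\"ahler $n$-manifold, with Riemannian metric $g$ and volume form $dV$. The letter $L$ denotes any Hermitian holomorphic line bundle with curvature form $\omega$.

\begin{defi}
We call $(M,\omega,L)$ $A$-controlled if $\Ric\ge-Ag$ and ${\rm vol}\,B_r(x)\ge A^{-1}r^{2n}$ for all $x\in M$ and $r\le1$.
\end{defi}

Then $(M,k\omega,L^k)$ is also $A$-controlled for every integer $k\ge1$. We assume this condition, and write $C,c$ for positive constants depending only on $n$ and $A$.

The following estimates are classical. Fix $x\in M$ and put $r_x={\rm dist}(x,\cdot)$. Let $H_\tau=e^{-f_\tau}$ be the fundamental solution of $\partial_\tau=\Delta$ based at $x$. For $0<\tau\le1$, the Gaussian bounds \cite{LY} and Hamilton's gradient estimate \cite{Ha} give
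\begin{equation}\label{gauss}
c\,\tau^{-n}e^{-Cr_x^2/\tau}\le H_\tau\le C\tau^{-n}e^{-cr_x^2/\tau},\qquad
\tau|\nabla f_\tau|^2\le C(1+r_x^2/\tau).
\end{equation}
With volume comparison, the upper bound yields
\begin{equation}\label{moment}
\int_M(1+r_x^2/\tau)^2H_\tau\,dV\le C .
\end{equation}
It also yields a Sobolev inequality $\|w\|_{L^q}\le C\|w\|_{W^{1,2}}$ with $q=q(n)>2$; see \cite{SC}. Moser iteration, applied to the Bochner inequalities for $|s|^2$ and $|\nabla s|^2$, then gives
\begin{equation}\label{moser}
\|s\|_{L^\infty}+\|\nabla s\|_{L^\infty}\le C\|s\|_{L^2},\qquad s\in H^0(M,L).
\end{equation}
Finally, let $\Pi$ be the orthogonal projection onto holomorphic sections. For $k>A$ and smooth sections $\sigma$ of $L^k$, H\"ormander's estimate reads
\begin{equation}\label{horm}
\|\sigma-\Pi\sigma\|_{L^2}^2\le(k-A)^{-1}\|\db\sigma\|_{L^2}^2 .
\end{equation}

We need three lemmas. The first is the integrated form of Ni's entropy formula \cite{Ni}, the static analogue of Perelman's. Entropy is used in the same way to control Hessians in \cite{CJN}.

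\begin{lem}\label{entropy}
Let $G(\tau)=\int_M|2\tau\nabla^2f_\tau-g|^2H_\tau\,dV$. Then $\int_0^1G(\tau)\,\frac{d\tau}{\tau}\le C$.
\end{lem}

\begin{proof}
Put $S=\int fH\,dV$ and $I=\int|\nabla f|^2H\,dV=\int\Delta f\,H\,dV$. The heat equation and Bochner's formula give
$$S'=I,\qquad I'=-2\int_M\big(|\nabla^2f|^2+\Ric(\nabla f,\nabla f)\big)H\,dV .$$
So the function $\mathcal W=\tau I+S-n\log\tau$ satisfies
$$G\le4\tau^2\big(-\tfrac12I'+AI\big)-4\tau I+2n=-2\tau\mathcal W'+4A\tau^2I .$$
By \eqref{gauss} and \eqref{moment}, $\tau I$ and $|\mathcal W|$ are at most $C$ on $(0,1]$. Divide by $\tau$ and integrate.
\end{proof}

The second lemma deals with holonomy. Its proof is modelled on Anderson's use of volume comparison to bound fundamental groups \cite{An}.

\begin{lem}\label{frame}
There are an integer $m\ge1$ and $r_0>0$, depending only on $n$ and $A$, such that $L^m$ has a smooth section $e$ over $B_{r_0}(x)$ with $|e|=1$ and $|\nabla e|\le C$.
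\end{lem}

\begin{proof}
Let $\pi:Y\to M$ be the unit circle bundle of $L$, with the connection metric whose fibres have length $2\pi$. Since $\omega$ is parallel, the Ricci tensor of $Y$ has no mixed terms. It equals $\Ric-\frac12g$ horizontally and $\frac n2$ vertically. By Bishop's inequality, balls of radius $r\le2$ in $Y$ have volume at most $Cr^{2n+1}$.

Fix $y\in\pi^{-1}(x)$. If $\pi^{-1}(x)\subset B_r(y)$ for some $r\le1$, then $\pi^{-1}(B_r(x))\subset B_{2r}(y)$, and so $2\pi A^{-1}r^{2n}\le Cr^{2n+1}$. This bounds $r$ from below. Smoothing ${\rm dist}_Y(y,\cdot)$, we obtain a smooth real function $\Phi$ on $Y$ with $|\nabla\Phi|\le2$ whose oscillation on $\pi^{-1}(x)$ is at least $2c$.

Expand $\Phi=\sum_j\Phi_j$ in Fourier series along the fibres. Each $\Phi_j$ is a section of $L^j$ with $|\nabla\Phi_j|\le2$, and $|\Phi_{-j}|=|\Phi_j|$. Moreover
$$\sum_{j\ne0}|\Phi_j(x)|\ge c,\qquad\sum_jj^2|\Phi_j(x)|^2\le4 .$$
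By Cauchy-Schwarz there is $J=J(c)$ such that the terms with $|j|>J$ contribute at most $c/2$ to the first sum. Hence $|\Phi_j(x)|\ge c/4J$ for some $1\le j\le J$. Then $|\Phi_j|\ge c/8J$ on the ball of radius $r_0=c/16J$. Take $m=J!$ and $e=(\Phi_j/|\Phi_j|)^{m/j}$.
\end{proof}

The third lemma says that the Bakry-\'Emery estimate for $1$-forms survives an $L^1$-small error in the Hessian. For $d\mu=e^{-f}dV$, let $d_\mu^*$ be the adjoint of $d$ in $L^2(\mu)$.

\begin{lem}\label{gap}
For each $K$ there is $\epsilon=\epsilon(n,A,K)>0$ with the following property. Suppose that $\Ric\ge-\frac14g$, and that $f$ is smooth on an open set $U$, with $|\nabla f|\le K$ and $\int_U|\nabla^2f-g|\,dV\le\epsilon$. Then every smooth real $1$-form $\alpha$ with compact support in $U$ satisfies
$$\int|\alpha|^2d\mu\le2\int\big(|d\alpha|^2+|d_\mu^*\alpha|^2\big)\,d\mu .$$
\end{lem}

\begin{proof}
Normalize so that $\int(|\alpha|^2+|\nabla\alpha|^2)\,d\mu=1$, and put $\gamma=e^{-f/2}\alpha$. In view of the weighted Bochner formula
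$$\int\big(|d\alpha|^2+|d_\mu^*\alpha|^2\big)\,d\mu=\int\big(|\nabla\alpha|^2+(\Ric+\nabla^2f)(\alpha,\alpha)\big)\,d\mu,$$
it suffices to show that $\left|\int\langle\nabla^2f-g,\gamma\otimes\gamma\rangle\,dV\right|\le\frac14$.

We have $\|\gamma\|_{W^{1,2}}\le C_K$ with respect to $dV$. The Kato and Sobolev inequalities give $\|\gamma\|_{L^q}\le C_K$, so
$$\int_{|\gamma|>\Lambda}|\gamma|^2dV\le C_K\Lambda^{2-q},\qquad\Lambda\ge1 .$$
Write $\gamma\otimes\gamma=\Theta_1+\Theta_2$ with $\Theta_2=(1-\Lambda^2|\gamma|^{-2})_+\,\gamma\otimes\gamma$. Since $|\Theta_1|\le\Lambda^2$, the contribution of $\Theta_1$ is at most $\Lambda^2\epsilon$. The tensor $\Theta_2$ is Lipschitz, vanishes where $|\gamma|\le\Lambda$, and satisfies $|\nabla\Theta_2|\le4|\gamma||\nabla\gamma|$. Integrating the Hessian by parts,
$$\left|\int\langle\nabla^2f-g,\Theta_2\rangle\,dV\right|\le C_K\int_{|\gamma|>\Lambda}\big(|\gamma||\nabla\gamma|+|\gamma|^2\big)\,dV\le C_K\Lambda^{1-q/2}.$$
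Choose $\Lambda$ large, and then $\epsilon$ small.
\end{proof}

\section{Partial $C^0$-estimate and compactness}

Let $\rho_\ell=\sum|s_i|^2$, where $\{s_i\}$ is an $L^2$-orthonormal basis of $H^0(M,L^\ell)$. The following statement is essentially \cite[Theorem 1.2]{LS}. Only the proof is new.

\begin{theo}\label{partial}
There is an integer $\ell_0=\ell_0(n,A)$ such that, for every $A$-controlled $(M,\omega,L)$ and every positive multiple $\ell$ of $\ell_0$, we have $\rho_\ell\ge c(n,A,\ell)>0$.
\end{theo}

\begin{proof}
Fix $x\in M$. Let $m,r_0$ be as in Lemma \ref{frame}. Let $p$ be a large integer, to be chosen at the end, and put $R=r_0\sqrt{mp}/3\ge2$. Let $\epsilon\in(0,R^{-2})$ be small in terms of $n,A,R$. The constants $C,c$ do not depend on $p$ or $\epsilon$.

\vskip 0.05in\noindent
{\it Step 1: the scale.} By Lemma \ref{entropy}, for any $\delta\in(0,1)$ there is $\tau\in[\delta e^{-C/\delta},\delta]$ with $G(\tau)\le\delta$. Let $k$ be the largest multiple of $mp$ with $2k\tau\le1$, so that $0\le1-2k\tau\le2mp\delta$. We pass to $(M,k\omega,L^k)$, and from now on $g$, the norms and the balls $B_r=B_r(x)$ refer to $k\omega$. Let $d\mu=e^{-f}dV$ be the heat kernel measure of this metric at time $k\tau$. The quantity $G$ is invariant under parabolic rescaling. So if $\delta$ is small in terms of $n,A,p,\epsilon$, then $k\tau\in[\frac14,\frac12]$ and
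\begin{equation}\label{hess}
\Ric\ge-\tfrac14g,\qquad\int_M|\nabla^2f-g|^2d\mu\le\epsilon,\qquad k\le k_0(n,A,p,\epsilon).
\end{equation}
As $g$ is K\"ahler, $|k\omega-dd^cf|\le C|\nabla^2f-g|$. By \eqref{gauss} and \eqref{moment},
\begin{equation}\label{tail}
|\nabla f|\le CR\ \text{ on }B_{2R},\qquad\mu(M\setminus B_R)\le CR^{-4}.
\end{equation}

\vskip 0.05in\noindent
{\it Step 2: a frame.} Write $k=mpk'$, apply Lemma \ref{frame} to $(M,k'\omega,L^{k'})$, and take the $p$-th power of the resulting section. This is a unit section $e$ of $L^k$ over $B_{3R}$ with $|\nabla e|\le Cp/\sqrt{mp}\le CR$. Thus $\nabla e=-\ii\,a\otimes e$ for a real $1$-form $a$ with $da=k\omega$ and $|a|\le CR$. On $B_{2R}$ the form $b=a-d^cf$ satisfies
$$|b|\le CR,\qquad|db|\le C|\nabla^2f-g| .$$

\vskip 0.05in\noindent
{\it Step 3: the phase.} Choose cut-off functions $\chi$ and $\chi'$, equal to $1$ on $B_R$ and $B_{R^2}$ and supported in $B_{2R}$ and $B_{2R^2}$ respectively, with $|\nabla\chi|\le2R^{-1}$ and $|\nabla\chi'|\le2R^{-2}$. On the closed manifold $M$, solve $d_\mu^*du=d_\mu^*(\chi b)$ for a smooth real function $u$. Put $\alpha=\chi b-du$. By \eqref{hess} and \eqref{tail},
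$$d_\mu^*\alpha=0,\qquad\int|\alpha|^2d\mu\le\int|\chi b|^2d\mu\le CR^2,\qquad\int|d\alpha|^2d\mu\le C(\epsilon+R^{-4}).$$
On $B_{2R^2}$, both $|\nabla f|$ and $e^f$ are bounded in terms of $n,A,R$, by \eqref{gauss}. We can therefore fix $\epsilon=\epsilon(n,A,R)$ so small that \eqref{hess} implies the hypothesis of Lemma \ref{gap} on this ball. Applying the lemma to $\chi'\alpha$, we get
\begin{equation}\label{small}
\int_{B_{2R}}|\alpha|^2d\mu\le C\int|d\alpha|^2d\mu+CR^{-4}\int|\alpha|^2d\mu\le CR^{-2}.
\end{equation}

\vskip 0.05in\noindent
{\it Step 4: the section.} Put $\sigma_0=\exp(-f/2+\ii\,u)\,e$ and $\sigma=\chi\sigma_0$. Since $(d^cf)^{0,1}=\frac{\ii}{2}\db f$, we have
$$\db\sigma=\big(\db\chi-\ii\,\chi\,(b-du)^{0,1}\big)\otimes\sigma_0,\qquad|\sigma_0|^2dV=d\mu .$$
Here $b-du=\alpha+(1-\chi)b$, so \eqref{tail} and \eqref{small} give $\|\db\sigma\|_{L^2}\le C/R$. By H\"ormander's estimate, $s=\Pi\sigma$ satisfies
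$$\|s-\sigma\|_{L^2}\le C/R,\qquad\|s\|_{L^2}\le\|\sigma\|_{L^2}\le1 .$$
By \eqref{moser}, $|s|+|\nabla s|\le C$. By \eqref{gauss}, $|\sigma|\ge c_1=c_1(n,A)>0$ on $B_1$. If $|s(x)|<c_1/4$, then $|s-\sigma|\ge c_1/2$ on a ball of radius $c$, and hence $\|s-\sigma\|_{L^2}\ge c'(n,A)>0$. We choose $p=p(n,A)$ so large that this is impossible.

Now $k_0$ depends only on $n$ and $A$. Put $\ell_0=k_0!$. If $\ell_0$ divides $\ell$, the section $s^{\ell/k}$ gives the lower bound for $\rho_\ell(x)$.
\end{proof}

We return to the log Fano manifold and fix $t_0>0$. From now on, constants may depend on $t_0$ and on the data fixed in Section 2. A solution $\varphi$ gives a continuous Hermitian metric $h_0e^{-\varphi}$ on $L$, where $R(h_0)=\omega_0$. We take $L^2$-norms with respect to this metric and $\omega=\omega_0+dd^c\varphi$. On $\PP^N$ we put $\omega_{FS}=dd^c\log|Z|^2$. For a homogeneous polynomial $P$, we write $|P|_{FS}=|P(Z)|/|Z|^{\deg P}$, and $\|P\|$ for the Euclidean norm of its coefficients.

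\begin{cor}\label{embed}
There are a multiple $\ell$ of $\lambda$ and constants $C,C_m$ such that the following holds for every solution at a time $t\in[t_0,1)$. Let $\iota:M\to\PP^N$ be the embedding given by an orthonormal basis $s_0,\dots,s_N$ of $H^0(M,L^\ell)$, and let $m\ge1$. Then:

\noindent
{\rm (i)} $C^{-1}\le\sum|s_i|^2\le C$ and $\iota^*\omega_{FS}\le C\omega$;

\noindent
{\rm (ii)} every $s\in H^0(M,L^{m\ell})$ equals $P(s_0,\dots,s_N)$ for a homogeneous polynomial $P$ of degree $m$ with $\|P\|\le C_m\|s\|_{L^2}$;

\noindent
{\rm (iii)} $\|\sigma-\Pi\sigma\|_{L^2}\le\|\db\sigma\|_{L^2}$ for every smooth section $\sigma$ of $L^{m\ell}$.
\end{cor}

\begin{proof}
It is enough to treat the metrics $\omega_\nu$ of Theorem \ref{smooth}. Indeed, the Hermitian metrics converge uniformly and $\omega_\nu^i\to\omega^i$ weakly for each $i$, so the three statements pass to the limit. The volume is fixed, so by Bishop-Gromov the triples $(M,\lambda\omega_\nu,L^\lambda)$ are uniformly controlled. Theorem \ref{partial} and \eqref{moser} then give a multiple $\ell_1$ of $\lambda$ such that (i) holds for each multiple $\ell$ of $\ell_1$. For $\ell\ge A+1$, (iii) follows from \eqref{horm}.

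For (ii), let $\{e_i\}$ be an orthonormal basis of $H^0(M,L^{\ell_1})$, and let $s\in H^0(M,L^{k\ell_1})$. The sections $\sigma_i=\langle s,e_i\rangle/\rho_{\ell_1}$ of $L^{(k-1)\ell_1}$ satisfy $s=\sum e_i\sigma_i$ and $|\sigma_i|+|\db\sigma_i|\le C|s|$, with $C$ independent of $k$. By \eqref{horm} there is a uniform $k_1\ge A+1$ such that
$$\Big\|s-\sum e_i\,\Pi\sigma_i\Big\|_{L^2}\le\tfrac12\|s\|_{L^2}\qquad\text{for }k\ge k_1 .$$
Iterating, we get $s=\sum e_is_i'$ with $s_i'$ holomorphic and $\|s_i'\|_{L^2}\le C\|s\|_{L^2}$. Take $\ell=k_1\ell_1$. By repeated division, a unit-norm section of $L^{m\ell}$ is a sum of monomials of degree $(m-1)k_1$ in the $e_i$, multiplied by bounded holomorphic sections of $L^\ell$. Each monomial of degree $k_1$ in the $e_i$ is itself a bounded section of $L^\ell$. This proves (ii).
\end{proof}

Let $\varphi_j$ be solutions at times $t_j\in[t_0,1)$, with metrics $\omega_j$ and embeddings $\iota_j$. Let $\xi_j$ be a linear form of norm one which cuts out $\frac\ell\lambda E$ on $M_j=\iota_j(M)$. After passing to a subsequence, we have $t_j\to T$, $\xi_j\to\xi$, $M_j\to W$ in the Hilbert scheme, and $\iota_j(D_i)\to D_i^\infty$ as cycles. Put $D_\infty=\sum(1-\beta_i)D_i^\infty$. The support of $W$ is the Hausdorff limit of the $M_j$, and it is connected and of pure dimension $n$. As in \cite{DS}, normality will come from H\"ormander's estimate.

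\begin{prop}\label{normal}
$W$ is a normal variety, embedded by the complete linear system of $\cO_W(1)$.
\end{prop}

\begin{proof}
For large $m$, the degree $m$ parts of the homogeneous ideals converge: $I_m(M_j)\to I_m(W)$. Let $P$ have degree $m$ and vanish on the support of $W$. Then $\sup_{M_j}|P|_{FS}\to0$. By (i) and (ii), there are polynomials $P_j\to0$ with $P-P_j\in I_m(M_j)$. So $P\in I_m(W)$, and $W$ is reduced. By flatness, the $M_j$ converge smoothly to $W$, as local graphs, near each point of $W_\reg$.

Now let $m\ge1$ be arbitrary, and let $F$ be a section of $\cO(m)$ on the normalization of $W$. Write $F=P/Q$, where $P,Q$ are homogeneous polynomials and $Q$ vanishes on no component of $W$. Put $\psi=\log|Q|_{FS}^2$ and $\chi_K=\eta(\psi/K)$, where the cut-off function $\eta$ is $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$. Let $\kappa''=(\eta')^2$ with $\kappa=0$ near $-\infty$. Then $\kappa'$ is bounded and
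$$dd^c\kappa(\psi/K)=d\chi_K\wedge d^c\chi_K-K^{-1}(\deg Q)\,\kappa'(\psi/K)\,\omega_{FS}.$$
Integrating against $\omega_j^{n-1}$, we find $\int_{M_j}|\db\chi_K|^2\omega_j^n\le C/K$, where $C$ is independent of $j$ and $K$.

For fixed $K$ and large $j$, we have $|P/Q|_{FS}\le\sup|F|_{FS}+1$ on $M_j\cap{\rm supp}\,\chi_K$. Apply (iii) to $\sigma=\chi_KP/Q$, and then use (ii) and (i). We obtain polynomials $P_{j,K}$ of degree $m$ with
$$\|P_{j,K}\|\le C,\qquad\int_{M_j}|P_{j,K}-\chi_KP/Q|_{FS}^2\,\omega_{FS}^n\le C/K ,$$
again with $C$ independent of $j$ and $K$. Letting $j\to\infty$ and then $K\to\infty$ along subsequences, we see that $F$ is the restriction of a polynomial. As this holds for all $m$, $W$ is normal. Being connected, it is irreducible.

The case $m=1$ shows that linear forms surject onto $H^0(W,\cO(1))$. They also inject, since by (i) a linear form of norm one has supremum at least $c$ on every $M_j$.
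\end{proof}

We describe a Hermitian metric on $\cO(1)$ by its local weight $\phi$, so that a frame has squared length $e^{-\ell\phi}$. For example, $\phi_{FS}=\frac1\ell\log|Z|^2$.

\begin{prop}\label{limit}
There are a holomorphic section $\zeta$ of $K_W^{-\ell}\otimes\cO(-1)$ over $W_\reg$ with divisor $\ell D_\infty$, and a psh weight $\phi$ on $W$ with $\phi-\phi_{FS}$ bounded, which have the following properties. The current $\omega=dd^c\phi$ satisfies $\omega\ge c\,\omega_{FS}$, it is smooth on $W^\circ=W_\reg\cap\{\zeta\xi\ne0\}$, and
\begin{equation}\label{ke}
\omega^n=e^{-T\phi}\,|\zeta|^{-2/\ell}\,|\xi|^{-2(1-T)/\ell}.
\end{equation}
In particular $\Ric(\omega)=T\omega$ on $W^\circ$.
\end{prop}

The right side of \eqref{ke} is read as a density in local coordinates. It defines a measure independent of the coordinates and the frame.

\begin{proof}
On $M_j$, equation \eqref{path} can be written as
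$$(dd^c\phi_j)^n=e^{-t_j\phi_j}|\zeta_j|^{-2/\ell}|\xi_j|^{-2(1-t_j)/\ell},$$
where $\zeta_j$ is a suitably scaled section of $K_{M_j}^{-\ell}\otimes\cO(-1)$ with divisor $\ell\,\iota_j(D)$. By (i), $|\phi_j-\phi_{FS}|\le C$ and $dd^c\phi_j\ge c\,\omega_{FS}$.

Work in charts of $W_\reg$ over which the $M_j$ are graphs. There the equation gives $|\zeta_j||\xi_j|^{1-t_j}\le C$, so $|\zeta_j\xi_j|\le C$. Since $\xi_j\to\xi\not\equiv0$, the maximum principle shows that the $\zeta_j$ are locally bounded. A subsequence converges on $W_\reg$ to a section $\zeta$. It is nonzero because the total masses are bounded, and its divisor is $\ell D_\infty$ by the Poincar\'e-Lelong formula.

We may also assume that $\phi_j\to\phi$ in $L^1_{\rm loc}(W_\reg)$. The limit extends to a psh weight on $W$ by normality. On compact subsets of $W^\circ$, the form $dd^c\phi_j$ is bounded below and has bounded determinant, so it is bounded above. The Evans-Krylov and Schauder estimates now give smooth convergence there. Thus \eqref{ke} holds on $W^\circ$, and neither side charges the complement.
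\end{proof}

\section{Existence of the K\"ahler-Einstein metric}

Stability enters only in this section. We use the same notion as \cite{TW}, which goes back to \cite{Li15}.

\begin{defi}\label{stable}
A normal test configuration $(\cX,\cD,\cL)$ is a normal pair $(\cX,\cD)$ with a flat projective $\CC^*$-equivariant map to $\CC$ and an equivariant relatively ample $\QQ$-line bundle $\cL$, whose fibres over $\CC^*$ are isomorphic to $(M,D,L)$. Using a bar for the compactification over $\PP^1$ which is equivariantly trivial at $\infty$, put
$$w_{lcm}=\frac{n\,\bar\cL^{n+1}+(n+1)\,\bar\cL^n\cdot(K_{\bar\cX/\PP^1}+\bar\cD)}{(n+1)L^n}.$$
The pair $(M,D)$ is log K-polystable if always $w_{lcm}\ge0$, with equality exactly when $(\cX,\cD,\cL)\cong(M,D,L)\times\CC$.
\end{defi}

We now prove Theorem \ref{main}. Suppose that $(M,D)$ is log K-polystable and that there is no solution at time $1$.

\begin{lem}\label{blowup}
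There are $t_0>0$ and solutions $\varphi_j$ at times $t_j\in[t_0,1)$ with $\|\varphi_j\|_{C^0}\to\infty$.
\end{lem}

\begin{proof}
For $(\varphi,t)\in C^0(M)\times[0,1]$, let $\mathcal T(\varphi,t)$ be the function given by (a) for the normalized measure $c\,e^{-t\varphi}\mu_t$. The map $\mathcal T$ is continuous and compact, $\mathcal T(\cdot,0)$ is constant, and the fixed points of $\mathcal T(\cdot,t)$ are solutions at time $t$. If all these fixed points formed a bounded set, the Leray-Schauder theorem \cite[Theorem 11.6]{GT} would give one at time $1$. So they are unbounded.

By \cite{Ti87}, there is $\alpha_0>0$ such that $\int e^{-\alpha_0\varphi}\omega_0^n\le C$ for all $\omega_0$-psh $\varphi$ with $\sup\varphi=0$. If $t_0$ is small and $t\le t_0$, H\"older's inequality then bounds the right side of \eqref{path} in some $L^{p'}$ with $p'>1$. By (a), the solutions with $t\le t_0$ are uniformly bounded.
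\end{proof}

Apply Section 4 to this sequence, obtaining $T\in(0,1]$ and $W,D_\infty,\xi,\zeta,\phi,\omega$. Let
$$z_j=\big(M_j,(\iota_j(D_i))_i,[\xi_j]\big)\ \longrightarrow\ z_\infty=\big(W,(D_i^\infty)_i,[\xi]\big),$$
where {\it the last entry is omitted if $T=1$}. These are points in a product of a Hilbert scheme, Chow varieties and a projective space. We embed this product equivariantly in $\PP(V)$ for a representation $V$ of $G=SL(N+1,\CC)$. All the $z_j$ lie in one orbit $O$.

Let $X\in\mathfrak{gl}(N+1,\CC)$ be such that $g_s=e^{sX}$ fixes $z_\infty$ for all $s\in\CC$. Since $\zeta$ is determined up to scale by its divisor, $g_s^*\zeta=e^{as}\zeta$ for some $a\in\CC$. If $T<1$, then also $g_s^*\xi=e^{bs}\xi$; if $T=1$, put $b=0$. Define
$$\mathfrak c(X)=\frac{a+(1-T)b}{\ell}.$$
Note that $\mathfrak c({\rm Id})=-T/\ell$.

The next proposition is the form of the theorems of Matsushima and Futaki that we need; compare \cite{DT,BBEGZ,Ber}. The idea of producing holomorphic vector fields from equality in H\"ormander's estimate is Berndtsson's \cite{Bo}. We use it for the single metric $\omega$, so no geodesics are needed.

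\begin{prop}\label{aut}
The stabilizer of $z_\infty$ in $G$ is reductive. Moreover, let $X$ be as above and self-adjoint for some Hermitian norm on $\CC^{N+1}$. If $\omega_{FS}$ is defined by that norm, then
\begin{equation}\label{futaki}
\int_W\Big({\rm Re}\,\mathfrak c(X)+\frac T\ell\,\frac{\langle XZ,Z\rangle}{|Z|^2}\Big)\,\omega_{FS}^n=0 .
\end{equation}
\end{prop}

\begin{proof}
Adding a scalar to $X$ changes neither the induced vector field nor the real part of the integrand in \eqref{futaki}. So we consider any $X$ as above with $\mathfrak c(X)=0$. The functions $u_s=g_s^*\phi-\phi$ are uniformly bounded for $|s|\le2$. By \eqref{ke},
\begin{equation}\label{flow}
g_s^*\omega^n=(\omega+dd^cu_s)^n=e^{-Tu_s}\omega^n .
\end{equation}
Put $\theta=\partial_su_s|_{s=0}$ on $W^\circ$. The vector field induced by $X$ is the gradient $\nabla^{1,0}\theta$. All norms below refer to $\omega$. We shall use twice that almost every orbit of a real flow on $W_\reg$ avoids a given proper analytic subset, since such a set has real codimension at least two.

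\vskip 0.05in\noindent
{\it Step 1: if $v$ is the real or imaginary part of $2\theta$, then}
\begin{equation}\label{eigen}
v\in L^2,\qquad\int_Wv\,\omega^n=0,\qquad\|\db v\|_{L^2}^2\le T\|v\|_{L^2}^2 .
\end{equation}
For $x\in W^\circ$, the function $s\mapsto u_s(x)$ is subharmonic and uniformly bounded on $\{|s|\le2\}$. So its gradient is uniformly bounded in $L^2(\{|s|\le1\})$. For almost every $s$ we have $\partial_su_s(x)=\theta(g_sx)$. Integrating in $x$ and using \eqref{flow}, we get $\theta\in L^2$.

Replacing $X$ by $-\ii X$ if necessary, we may take $v=2\,{\rm Re}\,\theta$. For real $r$ we have $u_r=\int_0^rv\circ g_{r'}\,dr'$ almost everywhere. By \eqref{flow} and the density of continuous functions, $v\circ g_r\to v$ in $L^2$ as $r\to0$. Hence $u_r/r\to v$ in $L^2$, and also smoothly on compact subsets of $W^\circ$. Now $\int(1-e^{-Tu_r})\,\omega^n=0$, and integration by parts (on a resolution of $W$) gives
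\begin{align*}
\int_Wu_r(1-e^{-Tu_r})\,\omega^n&=\int_Wu_r\,(\omega^n-g_r^*\omega^n)\\
&=\sum_{i=0}^{n-1}\int_Wdu_r\wedge d^cu_r\wedge\omega^i\wedge g_r^*\omega^{n-1-i}.
\end{align*}
Divide these two identities by $r$ and $r^2$ respectively and let $r\to0$, using Fatou's lemma on the last sum. This proves \eqref{eigen}.

\vskip 0.05in\noindent
{\it Step 2: proof of \eqref{futaki}.} Consider the Monge-Amp\`ere energy
$$\mathcal E(\phi',\phi)=\frac1{n+1}\sum_{i=0}^n\int_W(\phi'-\phi)\,(dd^c\phi')^i\wedge(dd^c\phi)^{n-i}.$$
It is a cocycle and is invariant under $g_r$, so $\mathcal E(g_r^*\phi_{FS},\phi_{FS})=\mathcal E(g_r^*\phi,\phi)$ for any Fubini-Study weight. The right side lies between $\int u_r\,g_r^*\omega^n$ and $\int u_r\,\omega^n$, which are both $o(r)$ by Step 1. Differentiating the left side at $r=0$ gives $\int_W{\rm Re}\,\langle XZ,Z\rangle|Z|^{-2}\,\omega_{FS}^n=0$, as required.

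\vskip 0.05in\noindent
{\it Step 3: $Y=\nabla^{1,0}v$ is holomorphic.} Choose a nonempty affine Zariski open set $U\subset W^\circ$, and exhaust it by smoothly bounded strictly pseudoconvex domains $U_i$. Let $\Pi_i$ be the Bergman projection of $(U_i,\omega)$, and put $v_i=v-\Pi_iv$. Since $\omega\ge c\,\omega_{FS}$, every $L^2$ holomorphic function on $U$ extends to $W_\reg$, and is constant by normality. So weak limits of $\Pi_iv$ are constant, and $\|\Pi_iv\|^2=\langle\Pi_iv,v\rangle\to0$.

The solution of the $\db$-Neumann problem on $U_i$ \cite{FK} gives a $\db$-closed $(0,1)$-form $\alpha_i$, smooth up to the boundary and in the domain of $\db^*$, with $\db^*\alpha_i=v_i$. We have $\langle\alpha_i,\db v\rangle=\|v_i\|^2$. In the Morrey-Kohn-H\"ormander identity the boundary term is nonnegative and $\Ric(\omega)=T\omega$, so
$$\|\nabla^{0,1}\alpha_i\|^2+T\|\alpha_i\|^2\le\|v_i\|^2 ,$$
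with $L^2$-norms over $U_i$. Together with \eqref{eigen}, this gives
$$\|\nabla^{0,1}\alpha_i\|^2+T\|\alpha_i-T^{-1}\db v\|^2\le T^{-1}\|\db v\|^2-\|v_i\|^2\le\|v\|_{L^2(U)}^2-\|v_i\|^2\to0 .$$
Hence $\nabla^{0,1}\db v=0$, that is, $Y$ is holomorphic on $U$.

\vskip 0.05in\noindent
{\it Step 4: reductivity.} As $Y\in L^2$ and $\omega\ge c\,\omega_{FS}$, the field $Y$ extends to $W_\reg$, and then to $W$ by normality. The real flow $\gamma_r$ of $\ii\,Y$ is Hamiltonian on $U$. It therefore preserves $\omega$, which has no mass outside $U$. By \eqref{ke}, the poles of the density of $\omega^n$ on $W_\reg$ determine the divisor $D_\infty+\frac{1-T}{\ell}{\rm div}\,\xi$. So $\gamma_r$ preserves this divisor and, by continuity in $r$, each of its components. It follows that $\gamma_r$ preserves $\cO_W(1)\cong\cO_W(-\ell(K_W+D_\infty))$. By Proposition \ref{normal}, $\gamma_r$ is a projective transformation, and it fixes $z_\infty$.

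A linear lift of $\gamma_r$ changes $\phi$ by a bounded pluriharmonic function, hence by a constant. So $\gamma_r$ is projectively unitary for the $L^2$ inner product defined by $\phi$ and $\omega^n$. Let $\mathfrak h$ be the Lie algebra of the stabilizer in $G$, and let $\mathfrak k\subset\mathfrak h$ consist of the elements which are skew-Hermitian for this inner product. Applying the above to both parts of $\theta$, we find $\mathfrak h=\mathfrak k+\ii\,\mathfrak k$. Thus the identity component of the stabilizer is the complexification of a compact group.
\end{proof}

The following application of Luna's slice argument is \cite[Proposition 1]{D12}. We include the proof because points of $O$ may have infinite stabilizer.

\begin{lem}\label{luna}
There are $z\in O$ and a one-parameter subgroup $\tau\mapsto\tau^X$ of $G$ with $\lim_{\tau\to0}\tau^Xz=z_\infty$.
\end{lem}

\begin{proof}
Let $H$ be the stabilizer of $z_\infty=[y]$. Choose $H$-invariant complements $\mathfrak m$ to $\mathfrak h$ in $\mathfrak g$, and $V'$ to $\CC y+\mathfrak gy$ in $V$. Then $\Sigma=\{[y+v]:v\in V'\}$ is a linear representation of $H$ with origin $z_\infty$. The points of $\Sigma$ at which $\mathfrak m$ maps isomorphically onto the normal space of $\Sigma$ form an $H$-invariant Zariski open neighbourhood $\Sigma'$ of $z_\infty$. The map $G\times\Sigma'\to\PP(V)$ is a submersion, so $z_\infty$ is in the closure of $O\cap\Sigma'$. This intersection is transverse, with tangent space $\mathfrak hz$ at each point $z$. Hence its $H$-orbits are open in it, and there are finitely many of them. One of them has the origin of $\Sigma$ in its closure, and the Hilbert-Mumford criterion applies.
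\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Identify $M$ with the embedded copy given by $z$. Let $\cX\subset\PP^N\times\CC$ be the closure of $\{(\tau^Xx,\tau):x\in M,\ \tau\in\CC^*\}$. Define $\cD$ in the same way, and put $\cL=\frac1\ell\cO(1)$. The central fibre is $(\cX_0,\cD_0)=(W,D_\infty)$. Since $W$ is normal, this is a normal test configuration. Let $a,b$ be the weights attached to $X$, which are integers, and consider the affine function
$$w(t)=\frac{a+(1-t)b}{\ell}-t\,\frac{\bar\cL^{n+1}}{(n+1)L^n}.$$
We evaluate it at $T$, at $1$ and at $0$.

Choose a norm for which $X$ is self-adjoint. The average weight of $X$ acting by pull-back on $H^0(W,\cO(m))$, divided by $m$, has a limit as $m\to\infty$. There are two standard expressions for this limit (see \cite{D05} and \cite{BHJ}), which give
$$\frac{\int_W\langle XZ,Z\rangle|Z|^{-2}\,\omega_{FS}^n}{\int_W\omega_{FS}^n}=-\frac{\ell\,\bar\cL^{n+1}}{(n+1)L^n}.$$
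So \eqref{futaki} says that $w(T)=0$.

Take a section of $K_M^{-\ell}\otimes\cO(-1)$ with divisor $\ell D$, and extend it $\CC^*$-invariantly to a rational section $\bar\zeta$ of $K_{\bar\cX/\PP^1}^{-\ell}\otimes\cO(-1)$. Let $-a'$ be its order along $\cX_0$. Then $\tau^{a'}\bar\zeta$ has weight $a'$. Its restriction to $W_\reg$ has divisor $\ell D_\infty$, so it is a nonzero multiple of $\zeta$. Hence $a'=a$, and
$$K_{\bar\cX/\PP^1}+\bar\cD\sim_\QQ-\bar\cL+\tfrac a\ell\,\cX_0 .$$
It follows that $w(1)=w_{lcm}$.

\vskip 0.05in\noindent
{\it Case $T=1$.} Here $w_{lcm}=0$, so $(W,D_\infty)\cong(M,D)$ by polystability. Then \eqref{ke} provides a solution at time $1$, contrary to our assumption.

\vskip 0.05in\noindent
{\it Case $T<1$.} We first show that $z_\infty\notin O$. The stabilizer of $z$ is a linear algebraic group which preserves $\Gamma_0$. The finite measure $\mu_0$ is determined by its mass and by $\Ric(\mu_0)=2\pi[\Gamma_0]$, so it is preserved as well. If the stabilizer were infinite, it would contain an algebraic subgroup $\CC$ or $\CC^*$. This would give a nontrivial measure preserving real flow on $M$ all of whose orbits converge, contradicting Poincar\'e recurrence. So the stabilizer is finite, and the orbit map $G\to O$ is proper. If $z_\infty$ were in $O$, the embeddings $\iota_j$ would therefore differ by a bounded sequence in $G$. Corollary \ref{embed}(i) would then bound the oscillation of $\varphi_j$, contrary to Lemma \ref{blowup}.

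Next we show that $w(0)>0$, by a discrepancy argument as in \cite{OS}. Let $\bar\xi$ be the invariant extension of the linear form which cuts out $\frac\ell\lambda E$ on $M$. As for $\bar\zeta$, its order along $\cX_0$ is $-b$. Consider the rational $\ell$-canonical form
$$(\bar\zeta\bar\xi)^{-1}\otimes(d\tau/\tau)^{\otimes\ell}.$$
Its order along $\cX_0$ is $a+b-\ell$. On the birational model $M\times\CC$ its divisor is $-\ell\Gamma$, where $\Gamma=\Gamma_0\times\CC+M\times\{0\}$. Thus $w(0)=(a+b)/\ell$ is the log discrepancy of $\cX_0$ with respect to $(M\times\CC,\Gamma)$. This pair has simple normal crossings, and every coefficient except that of $M\times\{0\}$ is less than $1$. So every divisor other than $M\times\{0\}$ has positive log discrepancy \cite[Corollary 2.31]{KM}.

If $\cX_0$ were the divisor $M\times\{0\}$, the map $\cX\dashrightarrow M\times\CC$ would be an isomorphism in codimension one matching the relatively ample bundles. It would identify their section rings, and so be an isomorphism. Since both embeddings are given by complete linear systems, this would put $z_\infty$ in $O$. Therefore $w(0)>0$.

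Since $w$ is affine and $w(T)=0$ with $0<T<1$, we get $w_{lcm}=w(1)<0$. This contradicts polystability.

\vskip 0.05in
Both cases are impossible, so \eqref{path} has a solution at time $1$. By (b), it defines the required conic K\"ahler-Einstein metric.
\end{proof}

\begin{thebibliography}{BBEGZ}
\bibitem[An]{An} Anderson, M. T.: On the topology of complete manifolds of non-negative Ricci curvature. Topology, 29 (1990), 41--55.
\bibitem[Au]{Au} Aubry, E.: Finiteness of $\pi_1$ and geometric inequalities in almost positive Ricci curvature. Ann. Sci. \'Ecole Norm. Sup., 40 (2007), 675--695.
\bibitem[Ber]{Ber} Berman, R.: K-polystability of $\QQ$-Fano varieties admitting K\"ahler-Einstein metrics. Invent. Math., 203 (2016), 973--1025.
\bibitem[BBEGZ]{BBEGZ} Berman, R.; Boucksom, S.; Eyssidieux, P.; Guedj, V. and Zeriahi, A.: K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties. J. Reine Angew. Math., 751 (2019), 27--89.
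\bibitem[BBJ]{BBJ} Berman, R.; Boucksom, S. and Jonsson, M.: A variational approach to the Yau-Tian-Donaldson conjecture. J. Amer. Math. Soc., 34 (2021), 605--652.
\bibitem[Bo]{Bo} Berndtsson, B.: A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry. Invent. Math., 200 (2015), 149--200.
\bibitem[BHJ]{BHJ} Boucksom, S.; Hisamoto, T. and Jonsson, M.: Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs. Ann. Inst. Fourier, 67 (2017), 743--841.
\bibitem[CJN]{CJN} Cheeger, J.; Jiang, W. and Naber, A.: Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below. Ann. of Math., 193 (2021), 407--538.
\bibitem[CDS]{CDS} Chen, X.X.; Donaldson, S. and Sun, S.: K\"ahler-Einstein metrics on Fano manifolds, I--III. J. Amer. Math. Soc., 28 (2015), 183--278.
\bibitem[D05]{D05} Donaldson, S.: Lower bounds on the Calabi functional. J. Diff. Geom., 70 (2005), 453--472.
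\bibitem[D12]{D12} Donaldson, S.: Stability, birational transformations and the K\"ahler-Einstein problem. Surveys in Differential Geometry, 17. International Press, 2012.
\bibitem[DS]{DS} Donaldson, S. and Sun, S.: Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry. Acta Math., 213 (2014), 63--106.
\bibitem[DT]{DT} Ding, W.Y. and Tian, G.: K\"ahler-Einstein metrics and the generalized Futaki invariant. Invent. Math., 110 (1992), 315--335.
\bibitem[FK]{FK} Folland, G. B. and Kohn, J. J.: The Neumann problem for the Cauchy-Riemann complex. Princeton University Press, 1972.
\bibitem[GT]{GT} Gilbarg, D. and Trudinger, N.: Elliptic partial differential equations of second order, 2nd ed. Springer, 1983.
\bibitem[GZ]{GZ} Guedj, V. and Zeriahi, A.: Degenerate complex Monge-Amp\`ere equations. European Mathematical Society, 2017.
\bibitem[GP]{GP} Guenancia, H. and P\u aun, M.: Conic singularities metrics with prescribed Ricci curvature: general cone angles along normal crossing divisors. J. Diff. Geom., 103 (2016), 15--57.
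\bibitem[Ha]{Ha} Hamilton, R.: A matrix Harnack estimate for the heat equation. Comm. Anal. Geom., 1 (1993), 113--126.
\bibitem[KM]{KM} Koll\'ar, J. and Mori, S.: Birational geometry of algebraic varieties. Cambridge University Press, 1998.
\bibitem[Ko]{Ko} Ko\l odziej, S.: H\"older continuity of solutions to the complex Monge-Amp\`ere equation with the right-hand side in $L^p$: the case of compact K\"ahler manifolds. Math. Ann., 342 (2008), 379--386.
\bibitem[Li15]{Li15} Li, C.: Remarks on logarithmic K-stability. Commun. Contemp. Math., 17 (2015), 1450020.
\bibitem[Li22]{Li22} Li, C.: $G$-uniform stability and K\"ahler-Einstein metrics on Fano varieties. Invent. Math., 227 (2022), 661--744.
\bibitem[LY]{LY} Li, P. and Yau, S.-T.: On the parabolic kernel of the Schr\"odinger operator. Acta Math., 156 (1986), 153--201.
\bibitem[LS]{LS} Liu, G. and Sz\'ekelyhidi, G.: Gromov-Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below. Geom. Funct. Anal., 32 (2022), 236--279.
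\bibitem[LXZ]{LXZ} Liu, Y.; Xu, C. and Zhuang, Z.: Finite generation for valuations computing stability thresholds and applications to K-stability. Ann. of Math., 196 (2022), 507--566.
\bibitem[Ni]{Ni} Ni, L.: The entropy formula for linear heat equation. J. Geom. Anal., 14 (2004), 87--100.
\bibitem[OS]{OS} Odaka, Y. and Sun, S.: Testing log K-stability by blowing up formalism. Ann. Fac. Sci. Toulouse Math., 24 (2015), 505--522.
\bibitem[SC]{SC} Saloff-Coste, L.: Aspects of Sobolev-type inequalities. Cambridge University Press, 2002.
\bibitem[Ti87]{Ti87} Tian, G.: On K\"ahler-Einstein metrics on certain K\"ahler manifolds with $C_1(M)>0$. Invent. Math., 89 (1987), 225--246.
\bibitem[Ti15]{Ti15} Tian, G.: K-stability and K\"ahler-Einstein metrics. Comm. Pure Appl. Math., 68 (2015), 1085--1156.
\bibitem[TW]{TW} Tian, G. and Wang, F.: On the existence of conic K\"ahler-Einstein metrics. arXiv:1903.12547.
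\bibitem[Zh]{Zh} Zhang, K.: A quantization proof of the uniform Yau-Tian-Donaldson conjecture. J. Eur. Math. Soc., 26 (2024).
\end{thebibliography}
\end{document}
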